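\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\H{\mathbb{H}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\L{\mathcal{L}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capacity}{cap}
\DeclareMathOperator{\fil}{fill}

\begin{document}

\title{The loop soup phase transition at CLE(4) is of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The clusters of a Brownian loop soup of intensity $c=1$ are described by $\CLE_4$. When $c>1$, all loops belong to one cluster, but loops of many different sizes are needed to hold it together.

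We show that the number of scales needed is of order $(c-1)^{-1/2}$. The critical intensity for the percolation of loops with diameter between $1$ and $R$ exceeds $1$ by an amount of order $1/\log^2R$, and $\CLE_4$ remains the scaling limit in a window of this width. For random walk loops in the half-plane, the percolation probability is $\exp(-\Theta((c-1)^{-1/2}))$ as $c\downarrow1$. The transition thus has an essential singularity of Berezinskii--Kosterlitz--Thouless type.

The main idea is to compare a cluster with an independent critical object by conformal restriction, and to estimate the resulting weight using Gaussian free field level lines whose height depends on the scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Description of our main results}

The conformal loop ensemble $\CLE_4$ can be obtained from the level lines of a Gaussian free field (GFF), from variants of $\SLE_4$, or from a Brownian loop soup. In the last construction it appears at a phase transition. This paper is about the nature of that transition.

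Let $m$ be one half of the Brownian loop measure of \cite{LW04}. A loop soup $\L_c$ of intensity $c$ is a Poisson point process with intensity $cm$, and we couple these processes so that they increase with $c$. Two loops are in the same cluster if a finite chain of intersecting loops joins them.

\begin{thm}[\cite{SW12}, see \cite{Lup19} for the normalization]\label{thm:sw}
Consider the loops of $\L_c$ in the unit disk $\D$. If $0<c\le1$, the outer boundaries of the outermost clusters form a $\CLE_\kappa$, where $\kappa\in(8/3,4]$ and $c=(3\kappa-8)(6-\kappa)/(2\kappa)$. If $c>1$, there is only one cluster.
\end{thm}

Let us explain informally why this transition should be unusual. The exploration of a $\CLE_\kappa$ along a path is governed by a stable process of index $\alpha=8/\kappa-1$, and
\begin{equation}\label{eq:calpha}
c=1-\frac{3(\alpha-1)^2}{1+\alpha}\;.
\end{equation}
At $c=1$ this process is a Cauchy process, to which any drift $\mu$ can be added without breaking scale invariance. This yields a one-parameter family of explorations $\SLE_4^{\langle\mu\rangle}(-2)$, whose trunks are GFF level lines at different heights \cite{MSW17}. Lehmkuehler \cite{Leh21} found the relation between $\mu$ and the height by letting $\kappa\uparrow4$, and he describes the parameter as the strength of a glue between the $\CLE_4$ loops. So at $c=1$ one can glue loops together in a way that looks the same at all scales. For $c>1$, equation \eqref{eq:calpha} has no real solution. One then expects the glue supplied by the additional loops to build up from scale to scale, very slowly at first, until everything sticks together.

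To measure this effect, we remove the smallest loops. Let $\L_c^\epsilon$ consist of the loops of $\L_c$ with diameter at least $\epsilon$.

\begin{thm}\label{thm:window}
There are constants $0<a<b<\infty$ such that the following holds for every $\delta>0$, with probability tending to $1$ as $\epsilon\to0$. Let $c=c(\epsilon)\ge1$ and consider the loops of $\L_c^\epsilon$ in $\D$.
\begin{enumerate}[(i)]
\item If $c-1\le a/\log^2(1/\epsilon)$, then each cluster that meets $(1-\delta)\D$ lies in the $\delta$-neighborhood of the region enclosed by a single loop of the $\CLE_4$ defined by $\L_1$.
\item If $c-1\ge b/\log^2(1/\epsilon)$, then some cluster comes within distance $\delta$ of every point of $\D$.
\end{enumerate}
\end{thm}

Each cluster of $\L_1$ is an increasing union of clusters of $\L_1^\epsilon\subset\L^\epsilon_c$, so (i) says that the macroscopic picture is still that of $\CLE_4$. We can also phrase the result in the full plane. The loops of $\L_c$ with diameter in $[1,R]$ form a percolation model with finite range of dependence. Let $c_*(R)$ be its critical intensity for the existence of an unbounded cluster.

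\begin{thm}\label{thm:threshold}
There are constants $0<a<b<\infty$ such that for all large $R$,
\[
1+\frac{a}{\log^2R}\le c_*(R)\le1+\frac{b}{\log^2R}\;.
\]
\end{thm}

In other words, the range of sizes needed for percolation at intensity $c$ is $\exp(\Theta((c-1)^{-1/2}))$.

\subsection{Reformulation in terms of lattice loop percolation}

On a lattice, the cutoff at small scales comes with the model. Let $m^\#$ be the measure that gives mass $4^{-n}/(2n)$ to each rooted nearest-neighbor loop of length $n\ge2$ in $\Z^2$. The random walk loop soup of intensity $c$ is a Poisson point process with intensity $cm^\#$. Percolation of such loops was studied by Le Jan and Lemaire \cite{LJL13}. Consider the loops in the half-plane $\Z\times\{1,2,\dots\}$, and let $\theta(c)$ be the probability that $(0,1)$ is in an infinite cluster. Lupu \cite{Lup16b} proved that $\theta(c)>0$ if and only if $c>1$.

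\begin{thm}\label{thm:lattice}
There are constants $0<a<b<\infty$ such that for all $c>1$ close to $1$,
\[
\exp\Big(-\frac{b}{\sqrt{c-1}}\Big)\le\theta(c)\le\exp\Big(-\frac{a}{\sqrt{c-1}}\Big)\;.
\]
Moreover, Theorem \ref{thm:threshold} also holds for the random walk loops in $\Z^2$ of diameter at most $R$.
\end{thm}

In particular $\theta(c)$ vanishes faster than any power of $c-1$. The works \cite{SW12,Lup16b,BCL16,Lup19} locate the transition and identify the scaling limits for $c\le1$. We are not aware of earlier results on the order of the transition.

The same type of singularity occurs in the Potts model, whose correlation length at the transition point is $\exp((\pi^2+o(1))/\sqrt{q-4})$ as $q\downarrow4$. This was proved in \cite{DGHMT21} using the Bethe ansatz. Physicists explain it by the collision of two renormalization group fixed points \cite{CNS80,GRZ18}, and the heuristic discussion above is borrowed from that picture. Our proofs do not use an exact solution of the model with $c>1$.

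\subsection{Outline and comments}

The following observation is behind the exponent $1/2$. The boxes near the boundary that an $\SLE_4$ visits, arranged by the logarithm of their size, behave like a critical branching process. Suppose that each individual in the first $n$ generations of such a process receives a reward $s$. The logarithm of the exponential moment of the total reward then follows approximately the equation $U'=U^2+s$, which blows up when $n$ is of order $s^{-1/2}$. Brunet and Derrida \cite{BD97} found a shift of the same order $1/\log^2$ for fronts with a cutoff. In our setting $s=c-1$, and the reward is the mass of the additional loops that join a curve to a cluster.

We will not construct this branching process. We instead bound the exponential moment directly by shifting the GFF. Section \ref{sec:soups} contains the identity that makes this moment appear. Section \ref{sec:super} shows that it is very large when $(c-1)\log^2(1/\epsilon)$ is large, and Section \ref{sec:sub} shows that it is close to $1$ when this quantity is small. The theorems are deduced in Section \ref{sec:wrap}.

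We do not obtain matching constants $a$ and $b$; see Remark \ref{rem:constant} for the expected value. Throughout, $C$ and $k$ denote large and small positive constants that may change from line to line.

\section{Loop soups and restriction}\label{sec:soups}

\subsection{Overview}

For a measure $\nu$ on loops, we write $\nu(A,K)$ for the mass of the loops that meet both $A$ and $K$. The \emph{cluster of a set} $K_0$ is the union of $K_0$ and of all loops joined to it by a finite chain.

Let $K$ be such a cluster in a soup with intensity $\nu$. Let $A$ be an independent random set that satisfies conformal restriction with $c=1$. We will compute
\[
\E\big(e^{\nu(A,K)};A\cap K=\emptyset\big)
\]
in two ways. If we integrate over $K$ first, we obtain $\P(A\cap K_0=\emptyset)$. If we integrate over $A$ first, we obtain the exponential moment of $(\nu-m)(A,K)$, where $A$ is now sampled in the complement of $K$. Bounds on this moment that are uniform in $K$ therefore tell us how large $K$ can be. In Section \ref{sec:super}, $A$ will be an $\SLE_4$. In Section \ref{sec:sub}, it will be a sign cluster of a GFF on a cable graph.

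\begin{remark}\label{rem:constant}
For $c>1$ close to $1$, equation \eqref{eq:calpha} gives $\alpha\approx1\pm i\sqrt{2(c-1)/3}$. Fitting half a period of $r^{\alpha-1}$ between the scales $1$ and $R$ suggests that $(c_*(R)-1)\log^2R\to3\pi^2/2$. This is only a heuristic, and it is not used below.
\end{remark}

\subsection{Some results on loop soups}

We use the following standard estimates (see \cite{LW04,LL10}). The first two hold for $m$, and also for $m^\#$ when $r$ is large enough in (b).
\begin{enumerate}[(a)]
\item The loops with diameter in $(r/2,r]$ that meet a given square of side $r$ have mass at most $C$.
\item The loops in $B(z,2r)\setminus B(z,r)$ that separate the two boundary circles have mass in $[k,C]$.
\item For $r'\ge2r\ge2$, the random walk loops in the half-plane that meet $B(0,r)$ and leave $B(0,r')$ have mass at most $Cr/r'$. For large $r$, those that visit $(0,1)$ and surround $B(3ir,r)$ have mass at least $kr^{-2}$.
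\end{enumerate}
We also recall from \cite{SW12} and \cite[Theorems 1 and 2]{ALS23} that the closures of the clusters of $\L_1$ in $\D$ are disjoint compact subsets of $\D$. Only finitely many of them have diameter above a given $\delta>0$, and a fixed point almost surely lies in none of them.

The first lemma is the usual restriction computation for loop soups, as in \cite{SW12,WW13}.

\begin{lemma}\label{lem:restriction}
Consider a Poisson point process of compact connected sets with intensity $\nu$, and two disjoint closed sets $K_0$ and $A$. Let $K$ be the cluster of $K_0$, and let $K^A$ be the cluster of $K_0$ formed by the sets that avoid $A$. Then for $f\ge0$,
\[
\E\big(f(K);K\cap A=\emptyset\big)=\E\big(f(K^A)e^{-\nu(A,K^A)}\big)\;.
\]
In particular $\E(e^{\nu(A,K)};K\cap A=\emptyset)=1$ if $\nu$ is finite.
\end{lemma}

\begin{proof}
We have $K\cap A=\emptyset$ if and only if no set of the process meets both $A$ and $K^A$, and in that case $K=K^A$. The sets that meet $A$ are independent of $K^A$.
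\end{proof}

The next lemma bounds a loop mass by a number of Whitney boxes.

\begin{lemma}\label{lem:count}
Let $A$ and $K$ be disjoint closed sets, with $A$ path-connected and of diameter at least $r_0$. Suppose that the part of $A$ within distance $5r_0$ of $K$ is covered by $S$ sets $b\subset A$ which satisfy $\diam b\le C_0\dist(b,K)$. Then the loops of diameter at most $r_0$ that meet $A$ and $K$ have mass at most $CS$, under both $m$ and $m^\#$. Here $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
For each $r=2^{-j}r_0$, $j\ge0$, tile the plane by squares of side $r$. Call a square relevant if it is within distance $r$ of both $A$ and $K$. By (a), it suffices to bound the total number of relevant squares.

If $Q$ is relevant, then $A$ contains a path of diameter at least $r/2$ that stays within distance $2r$ of $Q$ and $5r$ of $K$. Hence $\sum\diam(b)/r\ge1/2$, where the sum runs over the sets $b$ within distance $2r$ of $Q$ with $\diam b\le5C_0r$. Now sum over $Q$ and $r$. A given $b$ appears for a bounded number of squares of each size, so it contributes at most $C\sum_{r\ge\diam(b)/(5C_0)}\diam(b)/r\le C$.
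\end{proof}

Finally, we need to pass from Brownian loops to random walk loops. Similar arguments appear in \cite{BCL16}.

\begin{lemma}\label{lem:coupling}
Fix a bounded set $D$ and let $\epsilon=N^{-1/100}$. The Brownian loop soups and the random walk loop soups on $N^{-1}\Z^2$ with intensities $c\le2$ can be coupled so that the following holds with probability tending to $1$ as $N\to\infty$. Every loop in $D$ of either kind with diameter at least $\epsilon$ has a partner of the other kind within uniform distance $N^{-1}\log^2N$. If two such Brownian loops intersect, then so do their partners.
\end{lemma}

\begin{proof}
By \cite[Corollary 5.4]{LTF07}, outside an event of probability $O(1/N)$, the loops of duration greater than $1/N$ in a bounded region can be matched within distance $O(N^{-1}\log N)$. With high probability, all loops of diameter at least $\epsilon/2$ have duration at least $\epsilon^3$. So it remains to exclude, in lattice units, two loops of diameter at least $\epsilon N/2$ that come within distance $2\log^2N$ of each other without meeting.

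The first loop is chosen from a set of mass at most $C\epsilon^{-2}$. Fix it, and consider a second loop of length $n\ge\epsilon^3N^2$. These have total mass at most $C\sum_{n\ge\epsilon^3N^2}N^2n^{-2}\le C\epsilon^{-3}$. By invariance under change of root, we may assume at the cost of a factor $4$ that the close approach happens during the first $n/4$ steps. The first half of a bridge has bounded density with respect to simple random walk. During the $n/4$ steps after its first close approach, the walk travels distance $\epsilon^2N$ except with probability smaller than any power of $N$. By the Beurling estimate, it then misses the first loop with probability at most $C\epsilon^{-1}N^{-1/2}\log N$. The expected number of bad pairs is thus at most $C\epsilon^{-6}N^{-1/2}\log N$, which tends to $0$.
\end{proof}

\section{The case of a large excess of loops}\label{sec:super}

\subsection{Level lines with a scale-dependent height}

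Let $\gamma$ be an $\SLE_4$ in $\H$ from $-1$ to $1$. Fix a maximal $1$-separated set $\mathcal N\subset\H$ for the hyperbolic metric $|dz|/y$, where $y=\Im z$. For $z\in\mathcal N$, let $B_z$ and $B_z^+$ be the open hyperbolic balls around $z$ of radii $2$ and $3$. We say that $z$ is \emph{hit} if $\gamma$ meets $B_z$.

The following proposition says that a reward of order $n^{-2}$ on $n$ consecutive scales outweighs any fixed penalty elsewhere.

\begin{prop}\label{prop:reward}
There are universal constants $C_0,k_0>0$ with the following property. Fix $P>0$ and a compact set $Z\subset\overline\H$ disjoint from $\R\setminus(-1,1)$, and let $n$ be large enough. Suppose that $x_0+iy_0\in Z$ and $e^{-5n}\le y_0\le e^{-n}$. Set $I=[x_0-y_0,x_0+y_0]$ and
\[
\mathcal R=\{z\in\mathcal N\colon B_z\text{ meets }I\times(0,1]\text{ and }y_0e^{-n}\le\Im z\le y_0\}\;.
\]
Let $S$ be the number of hit points in $\mathcal R$. Let $S'$ be the number of hit points $z\notin\mathcal R$ such that $B_z$ meets $Z$. Then
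\[
\E\exp\big(C_0n^{-2}S-PS'\big)\ge\exp(e^{k_0n})\;.
\]
\end{prop}

We will deduce this from a Cameron--Martin inequality. Let $J\subset(-1,1)$ be a compact interval and $1\le L\le\Lambda$. Let $g\colon\R\to\R$ be equal to $-L$ on $J$, to $\Lambda$ on $\R\setminus[-2,2]$ and to $0$ elsewhere. We write $\hat g$ for its bounded harmonic extension to $\H$.

\begin{lemma}\label{lem:cm}
There are universal constants $C_1,k_1>0$ such that the following holds. For $u_0\in C_c^\infty(\H)$, put $u=\hat g+u_0$ and
\[
X_z=C_1\sup_{B_z}\big(y|\nabla u_0|+y^2|\Delta u_0|\big)-k_1\inf_{B_z^+}u^2\;.
\]
Then $\E\exp(\sum_{z\textup{ hit}}X_z)\ge e^{-C\Lambda}$, where $C$ depends only on $J$.
\end{lemma}

\begin{proof}
Let $G$ be the Green's function of $-\Delta$ in $\H$ and $2\lambda=\sqrt{\pi/2}$. Let $\omega_0$ be the harmonic measure of $\R\setminus[-1,1]$, and let $\omega_\gamma$ be the indicator function of the unbounded component of $\H\setminus\gamma$. By \cite{SS13,Dub09}, we can couple $\gamma$ with a GFF $h$ of mean $2\lambda\omega_0$ and covariance $G$ such that, given $\gamma$, $h$ is a zero boundary GFF in $\H\setminus\gamma$ plus $2\lambda\omega_\gamma$. Take $w$ bounded with compact support in $\H$. Computing $\E\,e^{\int wh}$ with and without conditioning on $\gamma$ gives
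\begin{equation}\label{eq:cm}
\E\exp\Big(2\lambda\int w(\omega_\gamma-\omega_0)-\frac12\int|\nabla f|^2\Big)=1\;,
\end{equation}
where $f$ equals $Gw$ on $\gamma$, vanishes on $\R$ and is harmonic elsewhere. We apply this to $w=w_\delta-\Delta u_0$, where
\[
w_\delta(x+iy)=\tfrac23\,\delta^{-2}g(x)\,1(\delta<y<2\delta,\ |x|<1/\delta)\;.
\]
Since $\partial_yG$ on $\R$ is the Poisson kernel, $Gw\to u$ locally uniformly as $\delta\to0$. We now bound the three contributions to \eqref{eq:cm}.

First, $0\le\omega_\gamma\le1$ and $g$ has a constant sign on each of its two parts. Hence
\[
\int w_\delta(\omega_\gamma-\omega_0)\le\int_{w_\delta<0}|w_\delta|\,\omega_0+\int_{w_\delta>0}w_\delta(1-\omega_0)\le C\Lambda\;.
\]

Second, $\int\omega_0\Delta u_0=0$. Take a smooth partition of unity $(\psi_z)$ subordinate to $(B_z)$ with $|\nabla\psi_z|\le C/y$, and write $\Delta u_0=\sum_z\operatorname{div}(\psi_z\nabla u_0)$. If $z$ is not hit, then $\omega_\gamma$ is constant on $B_z$ and the corresponding term integrates to zero against it. Therefore
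\[
\Big|\int\omega_\gamma\Delta u_0\Big|\le C\sum_{z\text{ hit}}\sup_{B_z}\big(y|\nabla u_0|+y^2|\Delta u_0|\big)\;.
\]

Third, if $z$ is hit, then $\gamma$ meets every hyperbolic circle around $z$ with radius in $(2,3)$. On each such circle, $\sup f^2$ is bounded by a constant times the squared $H^1$ norm of $f$ along the circle. Integrating over the radius gives $\inf_{B_z^+}(Gw)^2\le C\int_{B_z^+}(|\nabla f|^2+y^{-2}f^2)$. The balls have bounded overlap and $\int y^{-2}f^2\le4\int|\nabla f|^2$ by Hardy's inequality. So
\[
\int|\nabla f|^2\ge k\sum_{z\text{ hit}}\inf_{B_z^+}(Gw)^2\;.
\]

The exponent in \eqref{eq:cm} is thus bounded above by a deterministic constant that does not depend on $\delta$. Its limit superior as $\delta\to0$ is at most $C\Lambda+\sum_{z\text{ hit}}X_z$. The claim follows from Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reward}]
We will choose $u$ so that it decreases from $\Lambda$ to $-L$ as one approaches $I$, according to the Riccati equation from the introduction.

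\emph{Choice of $u$.} Choose $J$ with $Z\cap\R$ in its interior. Let $\eta\in(0,1/10)$ be a universal constant and $L\ge4$ a constant depending on $P$, both to be fixed below. Set $\sigma=30/(\eta n)$ and $\Lambda=e^{\eta n/8}$. Let $U\colon\R\to\R$ solve
\[
U'=-\eta\,\frac{U^2+\sigma^2}{\sqrt{1+U^2}}\;,\qquad U(0)=\Lambda\;.
\]
The time at which $U$ reaches $-L$ is at most $\sqrt2\,\eta^{-1}(\pi/\sigma+\log\Lambda+\log L)$, which is less than $n/2$ for large $n$. Directly from the equation,
\begin{equation}\label{eq:U}
|U'|+|U''|+|U'|^2\le3\eta(U^2+\sigma^2)\qquad\text{and}\qquad|(\log(U^2+\sigma^2))'|\le2\eta\;.
\end{equation}
Let $\bar U$ be $U$ truncated to $[-L,\Lambda]$ and $q=\bar U^2+\sigma^2$. We view these as functions on $\H$ through $t=\log(y_0/y)$. Then $q$ varies by a bounded factor on each $B_z^+$, and
\begin{equation}\label{eq:q}
q\ge\Lambda^2\min(1,y/y_0)\;.
\end{equation}

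Let $\zeta$ be a smooth non-decreasing function, with $\zeta'$ and $\zeta''$ bounded by a universal constant, such that $\zeta=0$ on $(-\infty,0]$, $\zeta(x)=x$ on $[1,\Lambda+L]$ and $\zeta=2\Lambda$ on $[3\Lambda,\infty)$. We call $I\times(0,1]$ the \emph{column}. Let $\chi\colon\H\to[0,1]$ be smooth with bounded hyperbolic derivatives, equal to $1$ within hyperbolic distance $10$ of the column and to $0$ beyond distance $11$. We apply Lemma \ref{lem:cm} to
\[
u_0=\chi\cdot\zeta(U+L)\ge0\;,
\]
which has compact support since it vanishes for $t\ge n/2$.

\emph{Points of the column.} Suppose that $B_z$ meets the column, so that $\chi=1$ on $B_z^+$. There, \eqref{eq:U} gives $y|\nabla u_0|+y^2|\Delta u_0|\le C\eta q$ with $C$ universal. We also have $0\le\hat g+L\le C\Lambda y$. Let $t_0$ be the zero of $U$. By \eqref{eq:U}, $e^{-t_0}\le(\sigma/\Lambda)^2$, so $\hat g+L\le\sigma$ wherever $U\le0$. It follows that
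\begin{itemize}
\item $u\ge\bar U$ where $U\ge0$,
\item $|u-U|\le\sigma$ where $1-L\le U\le0$,
\item $u\le-L/2$ where $U\le1-L$.
\end{itemize}
In each case $u^2+\sigma^2\ge q/4$. If $\eta$ is a small enough universal constant, we conclude that
\[
X_z\le-2k_2\,q(z)+k_1\sigma^2
\]
for a universal $k_2>0$. If $z\notin\mathcal R$, then $t(z)<0$ or $t(z)>n$, so $q(z)\ge L^2$. We fix $L$ such that $k_2L^2\ge P+k_1$ and $k_1L^2/4\ge P$. Then
\begin{equation}\label{eq:col}
X_z\le-k_2\,q(z)+k_1\sigma^2\,1(z\in\mathcal R)-P\,1(z\notin\mathcal R)\;.
\end{equation}

\emph{Other points.} There are at most $Cn$ other points $z$ for which $B_z^+$ meets the support of $u_0$, because they lie along the sides or the top of the column and $y_0\ge e^{-5n}$. Each of them has $X_z\le C\Lambda$. For all remaining points, $u=\hat g$ on $B_z^+$ and $X_z\le0$. Among these, at most $C\Lambda$ are such that $B_z$ meets $Z$ and $\Im z\ge k/\Lambda$. If $B_z$ meets $Z$ and $\Im z<k/\Lambda$ with $k$ small, then $\hat g\le-L/2$ on $B_z^+$, so $X_z\le-P$.

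\emph{The gain.} The curve $\gamma$ must cross the strip $I\times(0,\infty)$. If it visits this strip above height $1$, then some hit point $z$ has $\Im z\ge k$, so that $u\ge k\Lambda$ on $B_z^+$ and $X_z\le C\Lambda-k\Lambda^2$. Otherwise the balls of the hit points cover a crossing of the column. The imaginary parts of these points then add up to at least $ky_0$, and by \eqref{eq:q} the terms $k_2q(z)$ in \eqref{eq:col} add up to at least $k\Lambda^2$. In both cases
\[
\sum_{z\text{ hit}}X_z\le k_1\sigma^2S-PS'+C\Lambda n-k\Lambda^2\;.
\]
Lemma \ref{lem:cm} now gives the claim with $C_0=900k_1/\eta^2$ and $k_0=\eta/8$.
\end{proof}

\subsection{Crossings of rectangles}

\begin{prop}\label{prop:cross}
Let $D=(0,10)\times(0,1)$. There are $b,k>0$ such that the following holds for small $\epsilon$ and $c\ge1+b/\log^2(1/\epsilon)$. With probability at least $1-\exp(-\epsilon^{-k})$, a chain of loops of $\L_c^\epsilon$ in $D$ joins $\{\Re z\le1\}$ to $\{\Re z>9\}$.
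\end{prop}

\begin{proof}
All loop measures in this proof are restricted to $D$. Write $m=m^{\ge}+m^<$ according to whether the diameter is at least $\epsilon$. Let $K$ be the cluster of $K_0=[0,1]^2$ and let $\mathcal G=\{K\subset\{\Re z\le9\}\}$. On $\mathcal G$, let $D_K$ be the component of $D\setminus K$ adjacent to the right side of $D$. It is simply connected.

Let $\gamma$ be an independent $\SLE_4$ in $D$ between the points $10+i/2\pm i/8$, and let $\Sigma$ be the segment joining these points. By conformal restriction \cite{LSW03,Law09}, the law $\P_K$ of $\SLE_4$ in $D_K$ has density
\[
\Phi_K^{-1/4}e^{m(\gamma,K)}1(\gamma\cap K=\emptyset)
\]
with respect to the law of $\gamma$. Here $\Phi_K$ is the ratio of the boundary Poisson kernels of $D_K$ and $D$ between the two endpoints. On $\mathcal G$ we have $\Phi_K\ge k$. Lemma \ref{lem:restriction} therefore gives
\begin{equation}\label{eq:dual1}
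1\ge\E\big(e^{cm^\ge(\gamma,K)};\gamma\cap K=\emptyset,\ \mathcal G\big)\ge k\,\E\big(F(K);\mathcal G\big)\;,
\end{equation}
where
\[
F(K)=\E_K\exp\big((c-1)m^\ge(\gamma,K)-m^<(\gamma,K)\big)\;.
\]
We fix $K$ in $\mathcal G$ and bound $F(K)$ from below.

Let $\varphi\colon D_K\to\H$ be a conformal map that sends $\Sigma$ to $(\R\cup\{\infty\})\setminus(-1,1)$ and some boundary point on $K$ to $0$. By reflection, $\varphi$ extends to the disk $O=B(10+i/2,1/4)$. The ring $\varphi(O\setminus\Sigma)$ has a fixed modulus, and it separates $\varphi(\Sigma)$ from $0$ and from $\varphi(D_K\setminus O)$. Hence $\varphi(D_K\setminus O)$ lies in a set $Z$ as in Proposition \ref{prop:reward} that does not depend on $K$.

Slide a disk of radius $1/4$ leftwards along the midline of $D$, starting with center $9.5+i/2$, until it touches $K$. Let $z_0$ be the point at distance $\sqrt\epsilon$ from a touching point, on the corresponding radius. The harmonic measure of $\Sigma$ from $z_0$ in $D_K$ is at least $k\sqrt\epsilon$, by comparison with the union of the swept region and $(9,10)\times(0,1)$. It is at most $C\epsilon^{1/4}$ by the Beurling estimate. It is also comparable to $y_0$, where $x_0+iy_0=\varphi(z_0)\in Z$. So Proposition \ref{prop:reward} applies to $\varphi(\gamma)$ with $n=\frac18\log(1/\epsilon)$.

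The balls $B_z$ with $z\in\mathcal R$ are within hyperbolic distance $n+C$ of $\varphi(z_0)$. By the Koebe distortion theorem, their preimages are within distance $C\sqrt\epsilon\,e^{2n}=C\epsilon^{1/4}$ of $z_0$. They are also at distance at least $k\sqrt\epsilon\,e^{-2n}=k\epsilon^{3/4}$ from $\partial D_K$. In particular, their nearest boundary points are on $K$.

For each hit point $z\in\mathcal R$, choose $\xi\in\gamma\cap\varphi^{-1}(B_z)$ and let $r=\dist(\xi,K)$. Consider the loops that separate the boundary circles of $B(\xi,4r)\setminus B(\xi,2r)$. They lie in $D$, have diameter at least $\epsilon$, and meet both $\gamma$ and $K$. By (b), they have mass at least $k$. The disks $B(\xi,r/2)$ have bounded hyperbolic diameter in $D_K$, so they have bounded overlap. A comparison of areas then shows that each loop belongs to a bounded number of these families. Thus
\[
m^\ge(\gamma,K)\ge kS\;.
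\]

The part of $\gamma$ within distance $5\epsilon$ of $K$ is covered by the sets $\gamma\cap\varphi^{-1}(B_z)$, where $z$ runs over the points counted by $S'$. By the distortion theorem, each of these sets has diameter at most a constant times its distance to $K$. Lemma \ref{lem:count} gives $m^<(\gamma,K)\le PS'$ for a universal $P$.

If $b$ is large enough, then $k(c-1)\ge C_0n^{-2}$, and Proposition \ref{prop:reward} yields $F(K)\ge\exp(\epsilon^{-k_0/8})$. Together with \eqref{eq:dual1}, this bounds $\P(\mathcal G)$ as claimed.
\end{proof}

\section{The case of a small excess of loops}\label{sec:sub}

The arguments in this section take place on the lattice. The point is that the lattice has an exactly critical model which contains the random walk loop soup with $c=1$.

\subsection{Background on the cable graph}

Let $V$ be the set of points of $\Z^2$ in a disk, and $\partial V$ its outer vertex boundary. The cable graph is obtained by viewing the edges as segments. For $K\subset V$, let $\capacity_V(K)$ be the effective conductance between $K$ and $\partial V$. Let $G$ be the inverse of the graph Laplacian on $V\setminus K$ with zero boundary conditions. We need the following facts from \cite{Lup16a} and \cite[Section 2]{ALS20}.

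There is a loop measure $\tilde m$ on the cable graph, killed at $\partial V$, such that the loops which visit at least two vertices project to $m^\#$ restricted to $V$. There is also a measure on excursions from $\partial V$, under which the excursions that visit $K$ have mass $\capacity_V(K)/2$. Let $\Pi$ be a Poisson point process whose intensity is the sum of these two measures. Let $A$ be the cluster of $\partial V$ in $\Pi$, and $A^K$ the cluster formed by the paths that avoid $K$.

The occupation field of the paths that avoid $K$ can be written as $\phi^2/2$. Here $\phi$ is a GFF on the cable graph with covariance $G$ and boundary values $1$ on $\partial V$ and $0$ on $K$, and $A^K$ is the part of $\{\phi>0\}$ connected to $\partial V$. Given $A^K$ and the restriction of $\phi$ to it, $\phi$ is a zero boundary GFF in the complement of its closure. Similarly, the loops in a subdomain give a zero boundary GFF there. Their clusters are the sign clusters of this field, and it has the same Markov property for the union of the clusters that meet a given set.

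\subsection{An exponential moment}

\begin{prop}\label{prop:moment}
There is a universal $a>0$ such that the following holds for every $\eta\in(0,1/100)$ and all large $N$. Suppose that $V\subset B(0,2N)$, and that $K\subset V$ is connected with $\diam K\ge10\eta N$ and $\dist(K,\partial V)\ge10\eta N$. Then for $0\le s\le a/\log^2N$,
\[
\E\exp\big(s\,m^\#(A^K,K)\big)\le\exp(C_\eta/\log N)\;,
\]
where $m^\#$ is restricted to $V$ and $C_\eta$ depends only on $\eta$.
\end{prop}

In this subsection we abbreviate $A=A^K$, $\ell=\log N$ and $r(x)=\dist(x,K)$. Constants without an index $\eta$ are universal. Choose a maximal set $\mathcal W$ of vertices $z$ with $1\le r(z)\le\eta N$ such that the disks $B(z,r(z)/100)$ are disjoint. Let $b_z$ and $b_z^+$ be the sets of vertices in $B(z,r(z)/20)$ and $B(z,r(z)/2)$. The sets $b_z$ cover $\{1\le r\le\eta N\}$, and the sets $b_z^+$ have bounded overlap.

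We say that $z$ is \emph{hit} if $A$ meets $b_z$, and we let $S$ be the number of hit points. Let $\rho_z$ be the uniform probability measure on $b_z^+$, and define
\[
M_z=\sum_{x\in A}\rho_z(x)\phi(x)\ge0\;,\qquad M=\sum_{z\in\mathcal W}M_z\;.
\]
The proposition will follow from two inequalities that compare $S$ and $M$ in opposite directions.

\begin{lemma}\label{lem:fkg}
For $0\le t\le1$, we have $\E\,e^{tS}\le\E\,e^{CtM}$.
\end{lemma}

\begin{proof}
We claim that for each $z$ there is an increasing event $E_z$ for $\Pi$, of probability at least $k$, such that $M_z\ge k$ whenever $E_z$ holds and $z$ is hit. It will depend only on the loops that visit no vertex outside $b_z^+$. Let $\phi'$ be the zero boundary GFF defined by these loops, so that $|\phi'|\le|\phi|$. If $r=r(z)$ is bounded, we take the event that $|\phi'|\ge1$ on $b_z$.

For large $r$, let $\Gamma$ be a deterministic lattice loop that separates the boundary circles of $B(z,r/4)\setminus B(z,r/8)$. Let $\mathcal C$ be the union of the sign clusters of $\phi'$ that meet $\Gamma$. By the Markov property,
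\[
Y:=\sum_{x\in\mathcal C}\rho_z(x)\phi'(x)=\E\big((\rho_z,\phi')\,\big|\,\mathcal C,\phi'|_{\mathcal C}\big)\;.
\]
Thus $\E\,Y^4\le\E(\rho_z,\phi')^4\le C$. Moreover, $\E\,Y^2$ is at least the variance of $\E((\rho_z,\phi')\mid\phi'|_\Gamma)$. This variance equals $(\rho_z,(G'-G'_\Gamma)\rho_z)$, where $G'$ is the covariance of $\phi'$ and $G'_\Gamma$ is the Green's function killed also on $\Gamma$. We have $G'_\Gamma\le G'$ everywhere. Between $b_z$ and $B(z,r/3)\setminus B(z,r/4)$ we have $G'_\Gamma=0$ and $G'\ge k$. So $\E\,Y^2\ge k$, and $\P(|Y|\ge k)\ge k$ by the Paley--Zygmund inequality.

Let $E_z$ be the event that one of the loops under consideration separates the two circles and that its cluster $\mathcal C'$ satisfies $\sum_{x\in\mathcal C'}\rho_z(x)|\phi'(x)|\ge k$. By (b), the Mecke formula and the previous paragraph, the expected number of such loops is at least $k$. Their number is at most a Poisson variable with bounded mean, so $\P(E_z)\ge k$ by the Cauchy--Schwarz inequality. If $z$ is hit, then $A$ crosses the annulus and hence contains $\mathcal C'$. This proves the claim.

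Being hit is an increasing event. By the Harris--FKG inequality, for every $T\subset\mathcal W$,
\[
\P(\text{all }z\in T\text{ are hit})\le k^{-|T|}\,\P(M_z\ge k\text{ for all }z\in T)\;.
\]
Expanding the products, we obtain
\[
\E\,e^{tS}\le\E\prod_z\big(1+2t\,1(z\text{ is hit})\big)\le\E\prod_z\big(1+2tk^{-1}1(M_z\ge k)\big)\le\E\,e^{2tk^{-2}M}\;.\qedhere
\]
\end{proof}

The exponential identity in the next proof is the cable graph analogue of \eqref{eq:cm}. It goes back to the martingales used in \cite{LuW18,DW20}.

\begin{lemma}\label{lem:gauss}
For $t\ge0$, we have $\E\,e^{tM}\le e^{C_\eta(t\ell+t^2\ell^2)}\big(\E\,e^{Ct^2\ell^2S}\big)^{1/2}$.
\end{lemma}

\begin{proof}
Let $w=\sum_z\rho_z$ and $u=Gw$. Then $w\le Cr^{-2}1(r\le2\eta N)$. Consider a random walk started in $\{r\le R\}$, where $1\le R\le4\eta N$. Since $K$ is connected and has diameter at least $R$, the walk hits $K$ within $R^2$ steps with probability at least $k$. So its expected number of visits to $\{r\le R\}$ before hitting $K$ is at most $CR^2$. Summing over dyadic $R$ gives
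\begin{equation}\label{eq:ubound}
\|u\|_\infty\le C\ell\;.
\end{equation}
Let $p_z(x)$ be the probability that the walk from $x$ hits $b_z^+$ before $K\cup\partial V$. Since $G\rho_z\ge k$ on $b_z^+$ and $G\rho_z$ is superharmonic, $p_z\le CG\rho_z$. Hence
\begin{equation}\label{eq:pbound}
(w,p_z)\le C(u,\rho_z)\le C\ell\;.
\end{equation}

Call $z$ large if $r(z)\ge\eta N/2$. There are at most $C_\eta$ large points. A walk from the support of $w$ that reaches $\partial V$ must first visit $b_z^+$ for a large $z$. So $(w,\E\phi)\le C_\eta\ell$ by \eqref{eq:pbound}.

Let $p_A(x)$ be the probability that Brownian motion on the cable graph, started at $x$, hits the closure of $A$ before $K$. It then visits a vertex that is in $A$ or adjacent to a vertex of $A$. So $p_A(x)$ is at most $4$ times the probability that the walk hits a vertex of $A$ before $K$. For $x$ in the support of $w$, this requires a visit to $b_z^+$ for some $z$ that is hit or large. Let $G_A$ be the Green's function killed also on the closure of $A$. Then \eqref{eq:ubound} and \eqref{eq:pbound} give
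\[
Q:=(w,(G-G_A)w)\le\|u\|_\infty(w,p_A)\le C\ell^2(S+C_\eta)\;.
\]

Given $A$ and $\phi|_A$, the variable $(w,\phi)$ is Gaussian with mean $M$ and variance $(w,G_Aw)$. Hence $\E\exp(2tM-2t^2Q)=\exp(2t(w,\E\phi))$. By the Cauchy--Schwarz inequality,
\[
\E\,e^{tM}\le e^{t(w,\E\phi)}\big(\E\,e^{2t^2Q}\big)^{1/2}\;,
\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
If $t\le k/\ell^2$ with $k$ small and universal, the two lemmas give
\[
\E\,e^{tS}\le e^{C_\eta t\ell}\big(\E\,e^{Ct^2\ell^2S}\big)^{1/2}\le e^{C_\eta t\ell}\big(\E\,e^{tS}\big)^{1/2}\;.
\]
Since $S$ is bounded, $\E\,e^{tS}\le e^{2C_\eta t\ell}$.

Now apply Lemma \ref{lem:count} with $r_0=\eta N/6$ to the set formed by the vertices and full edges of $A$, together with the part of the lattice outside $V$. We cover it by its intersections with the disks $B(z,r(z)/20+1)$, where $z$ is hit. The loops in $V$ of diameter greater than $r_0$ have mass at most $C_\eta$. Therefore $m^\#(A,K)\le CS+C_\eta$, and we take $t=Cs$.
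\end{proof}

\subsection{Stability of $\CLE_4$}

We can now prove the lattice version of Theorem \ref{thm:window}(i). Let $a$ be as in Proposition \ref{prop:moment}.

\begin{prop}\label{prop:stable}
Let $1\le c\le1+a/\log^2N$, and let $\L^N$ consist of the random walk loops of intensity $c$ in $B(0,N+\sqrt N)$, rescaled by $1/N$. Couple them with the Brownian soups as in Lemma \ref{lem:coupling}, and fix $\delta>0$. With probability tending to $1$, each cluster of $\L^N$ that meets $(1-\delta)\D$ lies in the $\delta$-neighborhood of the region enclosed by a single loop of the $\CLE_4$ defined by $\L_1$ in $\D$.
\end{prop}

\begin{proof}
For a compact set $K\subset\overline\D$, let $\fil(K)$ be the complement of the unbounded component of $\C\setminus K$. Let $\capacity(K)$ be the infimum of $\int|\nabla f|^2$ over $f\in C_c^\infty(\D)$ with $f\ge1$ on $K$; it is infinite if $K$ meets $\partial\D$.

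Call a closed disk $K_0\subset\D$ generic if, almost surely, every cluster of $\L_1$ whose closure meets $K_0$ also meets its interior. For a given center, all but countably many radii are generic. Fix a generic $K_0$, and let $K$ be the union of $K_0$ and the closures of the clusters that meet it. Let $K^N$ be the cluster in $\L^N$ of the lattice points in $K_0$. Pass to a subsequence along which $(\L_1,K^N)$ converges in law to $(\L_1,K^\infty)$, with the Hausdorff topology in the second component. By Lemma \ref{lem:coupling}, $K\subset K^\infty$. We claim that
\begin{equation}\label{eq:fill}
K^\infty\subset\fil(K)\quad\text{almost surely.}
\end{equation}

Let $\eta=\eta_N\to0$ so slowly that Proposition \ref{prop:moment} applies and $C_\eta/\log N\to0$. Let $V=\Z^2\cap B(0,(1+20\eta)N)$, and let $A$ be the cluster of $\partial V$ in an independent process $\Pi$. We identify lattice sets with their rescaled versions, and we write $\nu$ for the intensity of $\L^N$. Since $m^\#$ is the projection of part of $\tilde m$, we have $\nu(A,K^N)-\tilde m(A,K^N)\le(c-1)m^\#(A,K^N)$ for loops in $V$. We apply Lemma \ref{lem:restriction} first to $\L^N$ and then to $\Pi$, and finally use Proposition \ref{prop:moment}. This gives
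\begin{align*}
\P(A\cap K_0=\emptyset)&\le\E\big(e^{\nu(A,K^N)};A\cap K^N=\emptyset\big)\\
&=\E\exp\Big(-\tfrac12\capacity_V(K^N)+(\nu-\tilde m)(A^{K^N},K^N)\Big)\\
&\le(1+o(1))\,\E\,e^{-\capacity_V(K^N)/2}\;.
\end{align*}
The sets $K^N$ are connected and macroscopic. By the Beurling estimate, their equilibrium potentials converge to that of $K^\infty$, and the energy is lower semicontinuous. So the limit superior of the right-hand side is at most $\E\,e^{-\capacity(K^\infty)/2}$.

For the left-hand side we use \cite[Sections 4 and 5]{ALS20}. There it is shown that $A$ converges in law, in the Hausdorff topology, to the closure of the cluster of $\partial\D$ formed by $\L_1$ and an independent Poisson process of Brownian excursions. Under the intensity of this process, the excursions that meet $K$ have mass $\capacity(K)/2$. If no excursion meets $K$, then by local finiteness the limiting set avoids $K_0$. Hence
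\[
\E\,e^{-\capacity(K)/2}\le\liminf_N\P(A\cap K_0=\emptyset)\le\E\,e^{-\capacity(K^\infty)/2}\;.
\]
Since $K\subset K^\infty$, the two capacities are almost surely equal, and they are finite. If the connected set $K^\infty$ had a point outside $\fil(K)$, it would contain a non-trivial continuum outside $\fil(K)$ and would have a strictly larger capacity. This proves \eqref{eq:fill}.

Finally, fix a countable family of generic disks whose interiors form a base of the topology of $\D$. When $K_0$ shrinks to a point $z$ within this family, $K$ decreases to the closed cluster containing $z$, or to $\{z\}$ if there is none. The fillings converge as well. The regions enclosed by the $\CLE_4$ loops are dense, and each cluster lies in the closure of one of them. By compactness, the closure of $(1-\delta)\D$ is covered by the interiors of finitely many disks of the family for each of which $\fil(K)$ is within $\delta/2$ of one such region. Applying \eqref{eq:fill} to every disk of the family completes the proof.
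\end{proof}

\section{Wrapping up the proofs of the main results}\label{sec:wrap}

\begin{proof}[Proof of Theorem \ref{thm:window}]
For (i), take $N=\lceil\epsilon^{-100}\rceil$. By Lemma \ref{lem:coupling}, with high probability every cluster of $\L^\epsilon_c$ in $\D$ lies within distance $o(1)$ of one cluster of $\L^N$. Since $\log N\sim100\log(1/\epsilon)$, the claim follows from Proposition \ref{prop:stable} after decreasing $a$.

For (ii), apply Proposition \ref{prop:cross} to a fixed finite family of small rectangles in $\D$. We choose them so that any crossings of them form a connected set that is $\delta$-dense in $\D$.
\end{proof}

We need one more fact about the critical soup: as $M\to\infty$, the largest diameter of a cluster formed by the loops of $\L_1$ in $\D$ with diameter at most $1/M$ tends to $0$. To see this, fix $\delta>0$ and $z\in\overline\D$. Consider the event that for every $M$, some such cluster of diameter at least $\delta$ meets $B(z,r)$. This is a tail event. Its probability is less than $1$ for small $r$, by the properties of $\L_1$ recalled in Section \ref{sec:soups}. So it has probability $0$, and we conclude by compactness.

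\begin{proof}[Proof of Theorem \ref{thm:threshold} and of its lattice version]
For the upper bound, consider rectangles of size $R/2\times R/20$. Loops inside them have diameter at most $R$. If $c\ge1+b/\log^2R$ with $b$ large, Proposition \ref{prop:cross} shows that the crossing described there occurs with probability tending to $1$. For random walk loops, the same follows from Lemma \ref{lem:coupling} with $N=R/20$, in a slightly enlarged rectangle. Crossings of disjoint rectangles are independent, and suitably placed perpendicular crossings intersect. A standard block argument now produces an unbounded cluster.

For the lower bound, fix a small $p_0>0$. Choose $M\ge4$ so large that, with probability at least $1-p_0$, all clusters formed by the loops of $\L_1$ in $\D$ with diameter at most $1/M$ have diameter at most $1/100$. Let $N=MR$ and $c=1+a/\log^2N$ with $a$ small. Rescale by $1/N$, and condition on the absence of loops of diameter greater than $1/M$ in the disk. The probability of this event is bounded below as $R\to\infty$. By Lemma \ref{lem:coupling}, its Brownian and lattice versions differ by an event of vanishing probability. So Theorem \ref{thm:window}(i) and Proposition \ref{prop:stable} remain valid under the conditioning.

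It follows that in both models, for large $R$,
\begin{equation}\label{eq:annulus}
\P\big(\text{a chain of loops of diameter at most $R$ joins $B(0,N/4)$ to $\partial B(0,N/2)$}\big)\le2p_0\;.
\end{equation}
This event depends only on the loops in $B(0,N)$. An unbounded cluster would give an infinite path of translates of this event on a grid of mesh about $N/10$. If $p_0$ is small enough, a Peierls argument excludes this.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
It remains to bound $\theta(c)$. Let $R=\exp(b/\sqrt{c-1})$ with $b$ large. The block argument above also works in the half-plane. It shows that with probability at least $1/2$, an infinite cluster meets $B(3iR,R)$. By (c), with probability at least $kR^{-2}$ some loop visits $(0,1)$ and surrounds this disk. The Harris--FKG inequality gives $\theta(c)\ge kR^{-2}$, which is the lower bound.

For the upper bound, let $\mathcal A_N=\{N/4\le|z|\le N/2\}$. By (a) and (c), the half-plane loops of diameter greater than $N/M$ that meet $\mathcal A_N$ have bounded mass. Together with \eqref{eq:annulus}, this gives $p>0$, $a>0$ and $N_0$ such that
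\begin{equation}\label{eq:block}
\P(\text{no chain of half-plane loops crosses }\mathcal A_N)\ge p\qquad\text{for }N_0\le N\le\exp(a/\sqrt{c-1})\;.
\end{equation}

Let $H\ge N_0$ be a large constant, and let $n$ be the largest integer with $H^{2n}\le\exp(a/\sqrt{c-1})$. For $1\le j\le n$, define the zone $Z_j=\{H^{2j-1}<|z|\le H^{2j+1}\}$. A loop \emph{spoils} the index $j$ if it meets $\mathcal A_{H^{2j}}$ and is not contained in $Z_j$. Such a loop is contained in no zone, so these loops are independent of the loops inside the zones.

By (c), the loops that spoil exactly $l$ indices, the smallest of which is a given $j$, have mass at most $CH^{-l}$. If $T$ is the number of spoiled indices and $H$ is large enough, then
\[
\E(1-p)^{-T}\le\exp\Big(Cn\sum_{l\ge1}H^{-l}(1-p)^{-l}\Big)\le e^{pn/2}\;.
\]
Suppose that $(0,1)$ is in an infinite cluster. Then for each unspoiled $j$, the annulus $\mathcal A_{H^{2j}}$ is crossed by a chain of loops contained in $Z_j$. These events are independent for different $j$, so \eqref{eq:block} gives
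\[
\theta(c)\le\E(1-p)^{n-T}\le e^{-pn/2}\;.
\]
Since $n\ge k/\sqrt{c-1}$ for $c$ close to $1$, the proof is complete.
\end{proof}

\end{document}
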